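\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dvg}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\C}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\cd}{\nabla}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\sff}{\mathbf A}
\newcommand{\mn}{\mathbf H}

\begin{document}
\title[Optimally pinched submanifolds]{Optimally pinched submanifolds of the sphere via Ricci flow with surgery}
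\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider closed $n$-dimensional submanifolds of a round sphere, of any codimension, for which $|\sff|^2$ is everywhere smaller than on the Clifford hypersurface $S^2\times S^{n-2}$ with the same mean curvature. For every $n\ge5$ we prove that such a submanifold is diffeomorphic to $S^n$ or to a connected sum of $S^{n-1}$-bundles over $S^1$. This extends a theorem of Langford, Lynch and Nguyen to a pinching condition which is sharp in every dimension and at every value of the mean curvature. It follows that the sphere theorem of Shiohama and Xu holds up to diffeomorphism. The main tool is a Ricci flow with surgery along the cylinders $S^{n-j}\times\R^j$, $j<n/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Simons \cite{Si} proved that a closed minimal submanifold $M^n$ of $S^{n+\ell}_K$, the sphere of curvature $K>0$, is totally geodesic if its second fundamental form $\sff$ is small enough. Without minimality, bounds on $\sff$ still control the topology, as Lawson and Simons \cite{LS} discovered. The natural bounds involve the mean curvature vector $\mn=\tr\sff$ through the functions
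\[
a_p\doteqdot nK+\frac{n|\mn|^2-(n-2p)|\mn|\sqrt{|\mn|^2+4p(n-p)K}}{2p(n-p)},\qquad 1\le p\le\tfrac n2.
\]
Shiohama--Xu \cite{SX} showed that, for $n\ge4$, a closed oriented submanifold with $|\sff|^2<a_1$ is homeomorphic to $S^n$. Vlachos \cite{V1} showed that $|\sff|^2<a_p$ forces the homology to vanish in degrees $p,\dots,n-p$; see \cite{V2,V3} for the equality case.

Geometric flows determine the smooth structure under stronger hypotheses \cite{Hu,AB,GX,LX}. In particular, Langford--Lynch--Nguyen \cite{LLN} used mean curvature flow with surgery to decompose $M$ as a connected sum of handles when $n\ge8$ and
\begin{equation}\label{eq:LLN}
|\sff|^2<\tfrac1{n-2}|\mn|^2+4K,
\end{equation}
and under more restrictive conditions when $n=5,6,7$. Condition \eqref{eq:LLN} implies positive isotropic curvature \cite{GX}, so the classification results of \cite{Br,Ch,Cho,CW,BT} now apply to it in all dimensions $n\ge5$. It is sharp only in the limit $|\mn|\to\infty$, however. We obtain the classification under the optimal condition.

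\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\ge5$, immersed in $S^{n+\ell}_K$ for some $\ell\ge1$. If
\begin{equation}\label{eq:pinch}
|\sff|^2<a_2=nK+\frac{n|\mn|^2-(n-4)|\mn|\sqrt{|\mn|^2+8(n-2)K}}{4(n-2)}
\end{equation}
everywhere, then $M$ is diffeomorphic to $S^n$ or to a connected sum of finitely many copies of $S^1\times S^{n-1}$ and of the nonorientable bundle $S^1\tilde\times S^{n-1}$.
\end{theorem}

We have
\[
\tfrac1{n-2}|\mn|^2+4K<a_2\le\tfrac1{n-2}|\mn|^2+nK\quad\text{and}\quad\min a_2=2\sqrt{2(n-2)}K.
\]
Thus \eqref{eq:pinch} is strictly weaker than the hypotheses of \cite{LLN}, and it does not imply positive isotropic curvature. It cannot be relaxed at any value of $|\mn|$: the hypersurfaces $S^2(r)\times S^{n-2}(\sqrt{1-r^2})\subset S^{n+1}$ with $\frac2n\le r^2<1$ satisfy $|\sff|^2=a_2$, and their mean curvatures fill $[0,\infty)$. The nonorientable summand occurs when $\ell\ge2$, as a thin tube in a twisted rank $n$ subbundle of the normal bundle of a circle.

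A special case is the diffeomorphism statement in a conjecture of Liu, Xu, Ye and Zhao \cite[Conjecture 1]{LX}. We make no claim about the convergence of mean curvature flow, which is also part of that conjecture.

\begin{corollary}\label{cor:SX}
A closed connected submanifold of $S_K^{n+\ell}$ of dimension $n\ge5$ with $|\sff|^2<a_1$ is diffeomorphic to $S^n$.
\end{corollary}

The analytic content of Theorem \ref{thm:main} is the following result.

\begin{theorem}\label{thm:handle}
Every closed submanifold of $S^{n+\ell}_K$ of dimension $n\ge7$ with $|\sff|^2<\frac1{n-2}|\mn|^2+nK$ is the boundary of a compact $(n+1)$-manifold built from handles of index less than $n/2$.
\end{theorem}

The maximum principle for mean curvature flow gives no control once $|\sff|^2>\frac{2n}3K$ at a point where $\mn=0$, so we evolve the induced metric by Ricci flow instead. The first step is to construct a convex function of the curvature tensor which is bounded by $|\mathring\sff|^2$ and whose ratio to the scalar curvature improves, except on cylinders. The idea that invariant cones should extend up to $S^{n/2}\times S^{n/2}$ goes back to conjectures of B\"ohm and Wilking. We then prove derivative estimates by a two-point maximum principle (cf.\ \cite{AC}). Next we refine Brendle's logarithmic Sobolev inequality \cite{Br2} and carry the resulting bound for Perelman's entropy \cite{Pe} through surgeries (cf.\ \cite{Zh}). The bound is good enough to exclude all quotients of cylinders. The surgery itself uses Hamilton's bending construction \cite{Ha}; for mean curvature flow through general cylindrical singularities, see \cite{Sz,BSW}. Finally, the Lawson--Simons averaging argument removes the handles of index greater than one. It also settles the cases $n=5,6$, in which there are no exotic spheres.

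\section{Preliminaries}

Until Section \ref{sec:top} we assume that $n\ge7$.

\subsection{Curvature tensors}

Matrices carry the Frobenius norm, $g$ is the identity, and $\mathring A$ or $A^\circ$ is the trace-free part of $A$. For algebraic curvature tensors we write $\ip S{S'}=\frac14S_{ijkl}S'_{ijkl}$, and $(\hat SA)_{ik}=S_{ijkl}A_{jl}$ for symmetric $A$. Then $\hat Sg=\Ric S$ and $\tr\hat S^2=3|S|^2$. For symmetric $A$ and skew $V$, put
\[
(A\wedge A)_{ijkl}=A_{ik}A_{jl}-A_{il}A_{jk},\qquad(O_V)_{ijkl}=2V_{ij}V_{kl}+V_{ik}V_{jl}-V_{il}V_{jk}.
\]
We define $A\wedge B$ by polarization and set $I=g\wedge g$. Then $2\ip S{A\wedge B}=\ip{\hat SA}B$,
\begin{equation}\label{eq:ip}
2\ip{A\wedge A}{B\wedge B}=\ip AB^2-\tr(ABAB),\qquad\ip S{O_V}=\tfrac34S_{ijkl}V_{ij}V_{kl}.
\end{equation}
Under Ricci flow, $\heat\Rm=2q(\Rm)$ in evolving orthonormal frames. Here $q(S)=S^2+S^\#$, that is,
\begin{equation}\label{eq:q}
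q(S)_{1212}=\tfrac12S_{12pq}S_{12pq}+S_{1p1q}S_{2p2q}-S_{1p2q}S_{2p1q}.
\end{equation}
Recall \cite{BW} that $\T(S,S',S'')=\ip{q(S,S')}{S''}$ is symmetric in its three arguments, that $q(I,S)=\Ric S\wedge g$, and that $\Ric q(S)=\hat S(\Ric S)$.

\begin{lemma}\label{lem:id}
\textup{(a)} With $U=\frac12(AB+BA)$, $V=\frac12(AB-BA)$, and the sum on the right taken over ordered pairs,
\[
q\Big(\sum A\wedge A\Big)=\sum_{A,B}\big(\ip ABA\wedge B-2A\wedge BAB+U\wedge U+O_V\big).
\]
\textup{(b)} If $A=\operatorname{diag}(a_i)$ and $d_{ijkl}=a_ia_j+a_ka_l-\frac12(a_i+a_j)(a_k+a_l)$, then
\[
\T(A\wedge A,S,S')=\tfrac12\ip{\hat SA}{\hat S'A}+\tfrac14\sum d_{ijkl}S_{ijkl}S'_{ijkl},
\]
and
\begin{equation}\label{eq:mixed}
2\T(A\wedge A,S,S)\le|\hat SA|^2+|\mathring A|^2\Big(|S|^2-\sum_{i<j}S_{ijij}^2\Big)-\sum_{i<j}(a_i-a_j)^2S_{ijij}^2.
\end{equation}
\textup{(c)} $\T(S,S,S)=\frac12\tr\hat S^3+\frac32\tr S^3$, where $S$ acts on $\Lambda^2\R^n$.
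\end{lemma}
\begin{proof}
Put $C=AB$. The contribution of the pair $(A,B)$ to \eqref{eq:q} is
\begin{multline*}
\ip AB(A_{11}B_{22}-A_{12}B_{12})-A_{11}(BAB)_{22}-(ABA)_{11}B_{22}\\
+A_{12}(BAB)_{12}+(ABA)_{12}B_{12}+C_{11}C_{22}+C_{12}^2-2C_{12}C_{21}.
\end{multline*}
Summing gives (a). Splitting $S_{1p2q}$ into its symmetric and skew parts in $p,q$ gives $q(S)=\sum\lambda_i^2A_i\wedge A_i+\frac12\sum\mu_a^2O_{\omega_a}$. Here $(\lambda_i,A_i)$ and $(\mu_a,\omega_a)$ are the eigenvalues and unit eigenvectors of $\hat S$ and $S$. This implies (c).

By \eqref{eq:q} and the Bianchi identity, the value of $q(A\wedge A,S)-A\wedge\hat SA$ on $(x,y,x,y)$ is $2S(Ax,Ay,x,y)-\frac12S(\omega,\omega)$, where $\omega=Ax\wedge y+x\wedge Ay$. This is the identity in (b).

The weights $d$ are unchanged on adding a multiple of $g$ to $A$, so we may take $\tr A=0$. We have $d_{ijij}=-\frac12(a_i-a_j)^2$ and $d_{ijkj}=-\frac12(a_j-a_i)(a_j-a_k)\le\frac14|A|^2$. Four distinct indices give three components $x_1,x_2,x_3$ of $S$ with sum zero, so $x_\alpha^2\le\frac23|x|^2$. Their weights $d_\alpha$ also sum to zero, and each is at least $-\frac12|A|^2$. Hence
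\[
\sum d_\alpha x_\alpha^2=\sum(d_\alpha+\tfrac12|A|^2)x_\alpha^2-\tfrac12|A|^2|x|^2\le\tfrac12|A|^2|x|^2.\qedhere
\]
\end{proof}

\subsection{A cubic inequality}

From now on $\Lambda\doteqdot1.07$.

\begin{proposition}\label{prop:cubic}
If $\scal S\le0$, then $\T(S,S,S)\le P_n|S|^3$, where $P_n\doteqdot2\Lambda\frac{n-2}n$.
\end{proposition}
\begin{proof}
Let $W$ maximize $\T(W,W,W)$ among unit Weyl tensors, with maximum $P$. Then $q(W)=PW$. Suppose that $P>P_n$.

Let $A$ be a unit trace-free eigenvector of $\hat W$ with the largest eigenvalue $\lambda$. The scalar-flat part of $A\wedge A$ has squared norm at most $\frac12(1-\frac1n)-\frac1{2n(n-1)}=\frac{n-2}{2(n-1)}$. Hence $\sum_{i<j}W_{ijij}^2\ge\lambda^2/\lambda_*^2$, where $\lambda_*^2=\frac{2(n-2)}{n-1}$. In particular $\lambda\le\lambda_*$, and this bound holds for every unit Weyl tensor. Moreover, $\sum_{i<j}(a_i-a_j)^2W_{ijij}=-\lambda$ and $\sum_{i<j}(a_i-a_j)^2=n$. So \eqref{eq:mixed} and Cauchy--Schwarz give
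\[
P\lambda=2\T(A\wedge A,W,W)\le1+k_n\lambda^2,\qquad k_n=\tfrac{(n-1)(n-4)}{2n(n-2)}.
\]
This inequality fails at $\lambda=\lambda_*$, where the right side is $\frac{2(n-2)}n$. It also fails at $\lambda=\frac34$: use $k_7=\frac9{35}$, and $k_n\le\frac{n-3}{2n}$ for $n\ge8$. By convexity, $\lambda<\frac34$. On the trace-free matrices, $\hat W$ has $N=\frac12(n-1)(n+2)$ eigenvalues $\lambda_i$, with sum $0$ and sum of squares $3$. Expanding $\sum(\frac34-\lambda_i)(\lambda_i+\frac4N)^2\ge0$ gives
\begin{equation}\label{eq:lam}
\tfrac12\tr\hat W^3\le\tfrac98-\tfrac6N.
\end{equation}

Next let $\mu=\mu_1>0$ be the largest eigenvalue of $W$, and put $s_a=|[\omega_1,\omega_a]|^2$. Then $s_1=0$, and $s_a\le2$ by \cite{BL}. The identities $I^\#=(n-2)I$ and $W\#I=-W$ give $\sum s_a=2(n-2)$ and $\sum s_a\mu_a=-2\mu$. Furthermore,
\[
P\mu-\mu^2=\tfrac12\sum\mu_a\mu_b\ip{[\omega_a,\omega_b]}{\omega_1}^2\le\tfrac12\sum s_a\mu_a^2\le1-\mu^2.
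\]
Thus $\mu\le1/P$ and $\sum s_a(\mu-\mu_a)\mu_a\le-2P\mu$. By Cauchy--Schwarz,
\[
\mu-\tr W^3\ge\tfrac12\sum s_a(\mu-\mu_a)\mu_a^2\ge\frac{(2P\mu)^2}{2\sum s_a(\mu-\mu_a)}=\frac{P^2\mu}{n-1}.
\]
Since $P>\frac98$, Lemma \ref{lem:id}(c) and \eqref{eq:lam} show that $\tr W^3>0$. Hence $\tr W^3\le\frac1P-\frac P{n-1}$, and
\[
\frac{2n+1}{2n-2}P_n-\frac3{2P_n}+\frac6N\le\frac98.
\]
But for $n=7,8,9,10$ the left side exceeds $1.15$, $1.18$, $1.21$, $1.23$ respectively. Its first two terms increase with $n$, and their sum exceeds $1.15$ at $n=11$. This contradiction proves the claim for Weyl tensors.

In general, write $S=W+Y\wedge g-cI$ with $\tr Y=0$ and $c\ge0$. Dropping the last term does not decrease $\T(S,S,S)$. Put $w=|W|$ and $z^2=|Y\wedge g|^2=\frac{n-2}4|Y|^2$. Polarizing Lemma \ref{lem:id}(b) gives $\T(Y\wedge g,S',S')=\frac12\ip{\hat S'Y}{\Ric S'}$ and $\T(Y\wedge g,Y\wedge g,W)=\frac{n-2}8\ip{\hat WY}Y$. Together with $|\tr Y^3|\le\frac{n-2}{\sqrt{n(n-1)}}|Y|^3$, this yields
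\[
\T(S,S,S)\le P_nw^3+\tfrac32\lambda_*wz^2+2\sqrt{\tfrac{n-2}{n(n-1)}}\,z^3\le P_n(w^3+1.275wz^2+0.46z^3).
\]
The bracket is the inner product of $(w,z)$ with $(w^2+0.6z^2,\,0.675wz+0.46z^2)$, and the latter vector has length at most $w^2+z^2$.
\end{proof}

\subsection{A logarithmic Sobolev inequality}

Let $R$ denote the scalar curvature. For $\tau>0$ and $u\ge0$ with $\sqrt u$ Lipschitz, set
\[
\W(u,\tau)\doteqdot\int\Big(\tau\big(4|\cd\sqrt u|^2+Ru\big)-u\log u-\big(n+\tfrac n2\log4\pi\tau\big)u\Big).
\]

\begin{proposition}\label{prop:logsob}
Let $M^n\to\R^N$ be a closed connected immersed submanifold, and let $\int u=1$. Suppose that, for some $H_0>0$,
\begin{equation}\label{eq:H0}
|\mn|\ge H_0\quad\text{and}\quad|\sff|^2\le\tfrac1{n-2}|\mn|^2+\tfrac{n-4}{n(n-2)}H_0^2
\end{equation}
on the support of $u$. Then $\W(u,\tau)\ge-0.83$ for all $\tau$.
\end{proposition}
\begin{proof}
We follow \cite{Br2}, keeping a factor which is discarded there. Suppose first that $u$ is smooth and positive. Put $a=\int u(|\cd\log u|^2+|\mn|^2-\log u)$ and solve
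\[
\dvg(u\cd\varphi)=u\big(\log u-|\cd\log u|^2-|\mn|^2+a\big).
\]
Then $\Delta\varphi\le\log u+\frac14|\cd\varphi|^2-|\mn|^2+a$. By minimizing $\varphi$ minus a linear function, we see that $(x,y)\mapsto\cd\varphi(x)+y$ maps the part of the normal bundle where $\cd^2\varphi-\ip\sff y\ge0$ onto $\R^N$. Its Jacobian there is
\[
\det(\cd^2\varphi-\ip\sff y)\le e^{z-n}\phi(z),\qquad z=\Delta\varphi-\ip\mn y,\quad\phi(z)=(z/n)_+^ne^{n-z}\le1.
\]
Pulling back the Gaussian measure of variance $2$ and completing the square in $y$ gives
\[
1\le(4\pi)^{-n/2}e^{a-n}\int u\,\sup(\phi*\gamma_x),
\]
where $\gamma_x$ is the Gaussian density on $\R$ of variance $2|\mn(x)|^2$. By approximation, this holds for all $u$.

Put $\theta=2H_0^2/n$ and $p=1+1/\theta$. Stirling's formula gives $\|\phi\|_p^p\le\sqrt{2\pi n/p}\,e^{1/(12np)}$. By H\"older's inequality, $\phi*\gamma_x\le(1+\theta)^{-1/2}e^{1/(12np^2)}$ wherever $|\mn|\ge H_0$. Therefore
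\begin{equation}\label{eq:a}
a-n-\tfrac n2\log4\pi\ge\tfrac12\log(1+\theta)-\tfrac1{12np^2}.
\end{equation}

The Gauss equation gives $R\ge\frac{n-3}{n-2}|\mn|^2-\frac{n-4}{n(n-2)}H_0^2\ge\frac{n-2}nH_0^2$ on the support of $u$. We may assume that $\tau$ minimizes $\W(u,\cdot)$, so that $2\tau\frac{n-2}nH_0^2\le n$. After scaling we may also assume that $\tau=\frac{n-2}{n-3}$. Then $\theta\le\theta_1=\frac{n(n-3)}{(n-2)^2}\in(1,1.12]$, and \eqref{eq:a} gives
\[
-\W(u,\tau)\le\tfrac n2\log\tfrac{n-2}{n-3}+\tfrac{n-4}{2(n-3)}\theta-\tfrac12\log(1+\theta)+0.004.
\]
The right side is convex in $\theta$. At $\theta=0$ it is less than $0.79$. At $\theta=\theta_1$ it is less than $0.83$, $0.81$, $0.82$ for $n=7,8,9$ respectively. For $n\ge10$ it is at most $5\log\frac87+\frac12-\frac12\log2+0.004<0.83$.
\end{proof}

\section{The pinching estimate for smooth flows}

\subsection{Preservation of pinching}

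Define
\[
\mathcal K\doteqdot\big\{\Psi:\ \ip{\hat\Psi A}A\le|\mathring A|^2\text{ for all }A,\ \ |\Psi|\le\Lambda\big\},\qquad\sigma(S)\doteqdot\max_{\Psi\in\mathcal K}2\ip\Psi S,
\]
and put $f\doteqdot\sigma/\scal$ when $\scal>0$. The function $\sigma$ is convex, nonnegative and $O(n)$-invariant. Small negative multiples of $I$ are interior points of $\mathcal K$, so an upper bound for $f$ bounds $|S|/\scal$. The curvature tensor of a submanifold of Euclidean space has the form $\sum A\wedge A$, so it satisfies $\sigma\le|\mathring\sff|^2$. Hence, for $m>1$,
\begin{equation}\label{eq:gauss}
|\sff|^2<\tfrac1m|\mn|^2\quad\Longrightarrow\quad R>0\ \text{ and }\ f<\tfrac{n-m}{n(m-1)}.
\end{equation}
The bound on the right is $\frac1{n-2}$ when $m=n/2$. When $m=n-j$ we denote it by $c_j$. A \emph{$j$-cylinder} is a positive multiple of $Q\wedge Q$, where $Q$ is an orthogonal projection of rank $n-j$.

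\begin{proposition}\label{prop:ODE}
Suppose that $\scal S>0$ and $f(S)<\frac1{n-2}$, and let $\Psi\in\mathcal K$ attain $\sigma(S)$. Then
\[
D\doteqdot f|\Ric S|^2-2\ip{q(S)}\Psi\ge0.
\]
Equality holds exactly when $S$ is a $j$-cylinder for some $j<n/2$, and then $f=c_j$.
\end{proposition}

We first estimate the commutator terms in Lemma \ref{lem:id}(a). For $V=\frac12(AB-BA)$, write $\C(A,B)=3|V|^2+2\ip\Psi{O_V}$.

\begin{lemma}\label{lem:comm}
Let $|\Psi|\le\Lambda$, and let $B=\operatorname{diag}(b_i)$ satisfy $|B|=1$ and $\hat\Psi B=B$.

\textup{(a)} Every symmetric $A$ satisfies $\C(A,B)\le\sum_{i\ne j}A_{ij}^2(\frac47+b_i^2+b_j^2)$.

\textup{(b)} If $|A|=1$, $\ip AB=0$ and $\hat\Psi A=A$, then $\C(A,B)\le\frac67$.
\end{lemma}
\begin{proof}
We may assume that $v=|V|^2>0$. To a pair $i\ne j$ associate $d=(b_i-b_j)^2\le2$ and $p=(b_i+b_j)^2$, so that $4V_{ij}^2=dA_{ij}^2$. Let $\mathbb E$ denote the average with weights $V_{ij}^2/v$. By \eqref{eq:ip},
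\begin{gather*}
|O_V|^2=\tfrac32(v^2+\tr V^4)\le\tfrac94v^2,\qquad\ip{O_V}{B\wedge B}=\tfrac38v\,\mathbb E(p-d),\\
2|B\wedge B|^2=1-\textstyle\sum b_i^4\le\mathbb E\big(1-\tfrac18(p^2+6pd+d^2)\big).
\end{gather*}

(a) Put $\Xi=O_V+3vB\wedge B$. Then $\C=2\ip\Psi\Xi\le\frac95\Lambda^2v+\frac59|\Xi|^2/v$, so
\[
\C\le v\,\mathbb E\big(5.811-\tfrac54d-\tfrac5{16}d^2+\tfrac54p-\tfrac{15}8pd\big).
\]
The right side of the claim is $v\,\mathbb E\big((\frac{16}7+2d+2p)/d\big)$. We have $d(\frac54-\frac{15}8d)\le2$. Comparison with the tangent line at $d=1.08$ gives $\frac54d^2+\frac5{16}d^3\ge3.7935d-2.246$. Hence $d(3.811-\frac54d-\frac5{16}d^2)\le2.281<\frac{16}7$ on $[0,2]$, which proves (a).

(b) Now let $\mathbb E$ be the mean of the two averages formed in the eigenbases of $B$ and of $A$. Then $4v\,\mathbb E(1/d)\le1$, and so $4v\le\mathbb Ed$. Also $2\ip{A\wedge A}{B\wedge B}=|V|^2-|U|^2\le v$. Put $\Xi=O_V+3v(A\wedge A+B\wedge B)$. Then $\C=2\ip\Psi\Xi-3v\le(\frac94\Lambda^2-3)v+\frac49|\Xi|^2/v$, so
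\[
\C\le v\,\mathbb E\big(4.58-d-\tfrac12d^2+p(2-3d)-\tfrac12p^2\big).
\]
The terms containing $p$ are at most $\frac12(2-3d)_+^2\le0.2/d$. The tangent line at $d=1.2$ gives $d^2+\frac12d^3\ge4.56d-3.168$, so the other terms are at most $3.21/d$. Thus $\C\le3.41v\,\mathbb E(1/d)<\frac67$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ODE}]
The operator $\mathcal LA=\mathring A-\hat\Psi A$ is nonnegative. By the Lagrange multiplier rule for convex constraints,
\[
S=S_0+e\Psi,\qquad S_0=\sum A\wedge A,\qquad\mathcal LA=0\text{ for each }A,
\]
where $e\ge0$, and $|\Psi|=\Lambda$ if $e>0$. After an orthogonal change of the family $\{A\}$, it consists of one matrix $h$ with trace $H\ge0$ and of mutually orthogonal trace-free matrices $B$. Put
\begin{gather*}
\nu=\tfrac{n-1}n,\quad s=\tfrac1nH^2,\quad u=|\mathring h|^2,\quad b=\textstyle\sum|B|^2,\quad w=u+b,\quad\eta=2e\Lambda^2,\\
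N=Hh,\quad E=\textstyle\sum A^2,\quad Z=\mathcal Lg=-\Ric\Psi,\quad\zeta=\tr Z\ge0.
\end{gather*}
Then $\ip NZ=0$ and
\[
\sigma=w+\eta,\qquad\Ric S=N-E-eZ,\qquad\scal S=(n-1)s-w-e\zeta.
\]
In particular $s>0$. Define
\[
x=\frac{(n-1)f}{1+f}\in[0,1),\qquad\xi=(1-x)s>0,\qquad\eta'=xs-w=\frac{\eta+fe\zeta}{1+f}.
\]
Then $s=w+\eta'+\xi$, and $\tilde E=E-\frac{1+x}nN$ has trace $-\eta'$.

We apply Lemma \ref{lem:id}(a), using $\hat\Psi A=\mathring A$ and $\ip{\hat\Psi U}U\le|\mathring U|^2$. Since $\tr(ABAB)=|U|^2-|V|^2$ and $\sum(|U|^2+|V|^2)=|E|^2$, we obtain
\[
2\ip{q(S_0)}\Psi\le\nu\sum\ip A{A'}^2-|E|^2-\tfrac1n\big(|N|^2-2\ip NE\big)+\sum\C(A,A'),
\]
with sums over ordered pairs. Direct expansion gives the two identities
\begin{align*}
f|\Ric S|^2+|E|^2+\tfrac1n\big(|N|^2-2\ip NE\big)&=\nu\tfrac{1+x}n|N|^2+|\tilde E|^2+f|\tilde E+eZ|^2,\\
\tfrac{1+x}n|N|^2-\sum\ip A{A'}^2&=\eta'(\xi+2w+\eta')+b\xi+\Pi,
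\end{align*}
where $\Pi=2\sum_B(u|B|^2-\ip hB^2)+\sum_{B\ne B'}|B|^2|B'|^2$. Hence $D\ge D_1+D_2$, where
\begin{align*}
D_1&=\nu(b\xi+\Pi)+|\tilde E^\circ|^2-\sum\C(A,A'),\\
D_2&=\nu\eta'(\xi+2w+\eta')+\tfrac1n\big(\eta'^2+f(\eta'-e\zeta)^2\big)-4e\T(S_0,\Psi,\Psi)-2e^2\T(\Psi,\Psi,\Psi).
\end{align*}

\begin{claim}
$D_1\ge\frac{n-2}nb\xi$.
\end{claim}
Put $\tilde h=\mathring h+\frac{(1-x)H}{2n}g$. Then $\tilde E^\circ=(\tilde h^2)^\circ+\sum(B^2)^\circ$, so $|\tilde E^\circ|^2\ge4\sum_B\ip{\tilde h^2}{(B^2)^\circ}$. Consider one matrix $B=\operatorname{diag}(b_i)$, normalized to have unit length, and put $y_i=b_i^2-\frac1n$. If the diagonal of $\tilde h$ is $\alpha B+z$ with $z\perp B$, then
\[
\sum\tilde h_{ii}^2y_i=\sum(\alpha y_i+b_iz_i)^2-\tfrac1n|z|^2.
\]
The component of $\tilde h$ orthogonal to $B$ has squared norm at most $u-\ip hB^2+\xi/4$. Consequently,
\[
4\ip{\tilde h^2}{(B^2)^\circ}\ge2\sum_{i\ne j}h_{ij}^2(b_i^2+b_j^2)-\tfrac4n\big(u-\ip hB^2\big)-\tfrac1n\xi.
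\]
Since $\nu-\frac2n\ge\frac47$ and $u-\ip hB^2\ge\sum_{i\ne j}h_{ij}^2$, Lemma \ref{lem:comm}(a) absorbs the terms $2\C(h,B)$. Since $\nu\ge\frac67$, Lemma \ref{lem:comm}(b) absorbs the terms $\C(B,B')$. This proves the claim.

\begin{claim}
$D_2\ge0$, with strict inequality if $e>0$.
\end{claim}
If $e=0$, then $\eta'=0$ and $D_2=0$. So let $e>0$, and hence $x>0$. Put $\beta=\frac\nu{1+f}>\frac{n-2}n$ and $\eta_2=\frac{fe\zeta}{1+f}=\frac{xe\zeta}{n-1}$. Then
\begin{align*}
\nu\eta'(\xi+2w+\eta')&=\beta\eta\big(\xi+2w+\tfrac\eta{1+f}\big)+\nu\eta_2\big((1+x)s-\eta_2\big),\\
\tfrac1n\big(\eta'^2+f(\eta'-e\zeta)^2\big)&=\tfrac{\eta^2}{n(1+f)}+\tfrac1n\eta_2e\zeta\ge\tfrac{\eta^2}{n(1+f)}+\nu\eta_2^2.
\end{align*}
Define $\lambda_A$ by $\ip{\hat\Psi\mathring A}{\mathring A}=\lambda_A|\mathring A|^2$. Then $\lambda_B=1$, and $\mathcal Lh=0$ implies $s\zeta/n=(1-\lambda_h)u$. With $y=x(1+x)$, the sum of the two expressions above is therefore at least
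\[
\beta\eta^2+\beta\eta(\xi+2w)+ey(1-\lambda_h)u.
\]
By Proposition \ref{prop:cubic}, $2e^2\T(\Psi,\Psi,\Psi)\le\frac{n-2}n\eta^2<\beta\eta^2$. In an eigenbasis of $A$ we have $\sum_{i<j}\Psi_{ijij}^2\ge\lambda_A^2/(2\nu)$, because $|\mathring A\wedge\mathring A|^2\le\frac\nu2|\mathring A|^4$. So \eqref{eq:mixed} gives
\[
4\T(A\wedge A,\Psi,\Psi)\le(2+2\Lambda^2-\lambda_A^2/\nu)|\mathring A|^2.
\]
On the other hand, $2\beta\eta w\ge(2\Lambda^2+\nu)ew$ for $n\ge7$, and $\beta\eta\xi\ge\frac32\frac{1-x}xeu$ because $u\le xs$. Since $2-1/\nu\le\nu$, the terms with $A=B$ are absorbed.

For $A=h$ we need $2-\lambda_h^2/\nu-y(1-\lambda_h)-\frac32\frac{1-x}x\le\nu$. After maximizing over $\lambda_h$, this becomes
\[
2-y+\tfrac\nu4y^2-\tfrac32\tfrac{1-x}x\le\nu.
\]
For $x\le\frac12$ the left side is at most $\frac12$. For $x\ge\frac12$ it is at most $1-\frac y2+\frac\nu4y^2$. This convex function of $y\in[\frac34,2]$ is at most $\nu$ at both endpoints, which proves the claim.

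Thus $D\ge0$. If $D=0$, then $e=b=0$ and $\tilde E=0$. So $h$ is a multiple of a projection of rank $n/(1+x)$, and $S$ is a $j$-cylinder with $f=c_j$. Conversely, a $j$-cylinder with $j<n/2$ has $f\le c_j<\frac1{n-2}$ and $q(S)=|\Ric S|^2S/\scal S$, so $D=0$.
\end{proof}

Consider a Ricci flow with $R>0$ and $f<\frac1{n-2}$. Extending a maximizer $\Psi$ by parallel transport gives a smooth lower barrier for $\sigma(\Rm)$. Hence, for every constant $c$,
\begin{equation}\label{eq:evolve}
\heat(\sigma-cR)\le2(f-c)|\Ric|^2-2D
\end{equation}
in the barrier sense. In particular, any bound $f\le f_*<\frac1{n-2}$ is preserved on closed manifolds.

\subsection{A supersolution}

\begin{lemma}\label{lem:G}
Given $f_*<\frac1{n-2}$, there are $\e,\gamma\in(0,1)$ with the following property. On any Ricci flow with $R>0$ and $f\le f_*$, the function $G=R-\e|\Ric|^2/R$ satisfies $R/2\le G\le R$ and
\[
\heat G\ge\gamma\big(|\cd G|^2/G+G^2\big).
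\]
\end{lemma}
\begin{proof}
Let $Q$ be the projection onto the orthogonal complement of a unit vector $v$, and put $\Psi=\frac1{n-2}(I-2Q\wedge Q)$. Then $|\Psi|<1$. Suppose that $QAQ=\lambda Q+A'$ with $A'$ trace-free, and that $A(v,v)=\lambda+y$. Then
\[
(n-2)\ip{\hat\Psi A}A\le(n-1)\big(2\lambda y-(n-4)\lambda^2\big)+|A'|^2\le\tfrac{n-1}{n-4}y^2+|A'|^2\le(n-2)|\mathring A|^2.
\]
So $\Psi\in\mathcal K$, and therefore $4\Ric(v,v)-R\le(n-2)f_*R$. Thus $Y=\Ric/R$ is uniformly less than $\frac12g$. The Bianchi identity $\dvg Y=(\frac12g-Y)\cd\log R$ now gives $|\cd\log R|\le C|\cd Y|$. The claim follows from
\[
\heat G\ge2|\Ric|^2+2\e R|\cd Y|^2-C\e R^2.\qedhere
\]
\end{proof}

\section{The estimates for surgically modified flows}

Let $(M,g_0)$ be as in Theorem \ref{thm:handle}. We may assume that $M$ is connected. As a submanifold of $\R^{n+\ell+1}$, it satisfies $|\sff|^2<\frac2n|\mn|^2$, and also \eqref{eq:H0} with $H_0^2=n^2K$. Let $k$ be the largest integer less than $n/2$. By \eqref{eq:gauss}, we can fix $f_*\in(c_k,\frac1{n-2})$ such that $f\le f_*$ for $g_0$.

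\subsection{Necks and surgery}

Fix a large integer $L$ and a small $\delta>0$. Let $0\le j\le k$ and $m=n-j$. A \emph{$j$-neck of radius $r$} is an embedding $\varphi$ of $S^m\times\{y\in\R^j:|y|\le2L\}$ such that $r^{-2}\varphi^*g$ is $\delta$-close in $C^4$ to the product metric $\bar g$. A $0$-neck is a component diffeomorphic to $S^n$, and surgery on it consists of discarding it.

For $j\ge1$, choose a smooth function $\psi$ with $\psi=0$ on $(-\infty,0]$, with $\psi''$ nondecreasing, with $\psi''(s)=e^{-1/s}$ for small $s>0$, and with $\psi''=2$ for $s\ge\e_1$. Here $\e_1=\e_1(n)$ is small. Put $s=L-|y|$, define $s_1$ by $\psi(s_1)=1$, and let
\[
\Sigma_L=\{(x,y)\in\R^{m+1}\times\R^j:\ |x|^2+\psi(s)=1,\ |y|\le2L\}\cong D^{m+1}\times S^{j-1}.
\]
Identify its part $\{s<s_1\}$ with a subset of the neck by $(x,y)\mapsto(x/|x|,y)$. Surgery replaces the neck by $\Sigma_L$ with the metric
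\[
r^2\big(g_{\Sigma_L}+\chi(s)(r^{-2}\varphi^*g-\bar g)\big),
\]
where $\chi$ is a fixed cutoff with $\chi=1$ for $s\le s_1/3$ and $\chi=0$ for $s\ge2s_1/3$. We call the result a \emph{capped neck}. Nothing changes where $|y|\ge L$. The old manifold is recovered from the new one by surgery on an embedded $S^{j-1}$.

\begin{lemma}\label{lem:surgery}
There are $C_0,\e_0>0$, depending only on $n$, such that the following hold for all large $L$ and small $\delta$.
\begin{enumerate}
\item On necks and capped necks, $4C_0^{-1}\le r^2R\le C_0$ and $|\cd^i\Rm|\le C_0R^{1+i/2}$ for $i\le2$.
\item Surgery does not decrease the minimum of $R$ on the neck, and does not increase the maximum of $\max\{f,c_j\}$. Each component of a capped neck contains a point where $f\le c_j-\e_0$.
\item $\W(u,\tau)\ge-0.835$ for all $\tau$, whenever $u$ is supported in a capped neck and $\int u=1$.
\end{enumerate}
\end{lemma}
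\begin{proof}
Take $r=1$. Part (1) is clear. Up to errors of order $1/L$, the principal curvatures of $\Sigma_L$ are $\lambda=(1-\psi+\psi'^2/4)^{-1/2}$ with multiplicity $m$, a simple one $\lambda_1$, and $j-1$ zeros. We have $1\le\lambda\le1+C\e_1$, and $0<\lambda_1\le\lambda$ for $s>0$.

For small $s>0$, surgery adds $-\psi Q+O(\psi'^2)ds^2$ to the metric, where $Q=g_{S^m}$. Both $\psi$ and $\psi'$ are $o(\psi'')$, and so are the first two derivatives of $\psi'^2$. Hence, in orthonormal frames, $\Rm$ is replaced by $\Rm+\psi''T$, where $T$ is as close as we like to $ds^2\wedge Q$ when $s$ and $\delta$ are small. This increases $R$. Moreover,
\[
Q\wedge Q+ds^2\wedge Q=(Q+\tfrac12ds^2)\wedge(Q+\tfrac12ds^2)
\]
has $f<c_j$ by \eqref{eq:gauss}, whereas $f(Q\wedge Q)=c_j$. So $f(\Rm+T)<f(\Rm)$. Since the sublevel sets of $f$ are convex, $f(\Rm+\psi''T)\le f(\Rm)$. This proves (2) on $\{s\le s_0\}$ for some $s_0(n)>0$. On $\{s\ge s_0\}$ we have $m\lambda^2+\lambda_1^2<(m\lambda+\lambda_1)^2/m$ and $R>m(m-1)$, with uniform margins. These survive for large $L$ and small $\delta$, and (2) follows from \eqref{eq:gauss}.

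Up to errors of order $\e_1+1/L$, we have $|\sff|^2\le m+\lambda_1$ on $\Sigma_L$, while the bound in \eqref{eq:H0} with $H_0=m$ is at least $\frac2nm^2+\lambda_1$. Since $\frac2nm^2\ge m+\frac mn$, condition \eqref{eq:H0} holds with $H_0$ slightly less than $m$. Extend $\Sigma_L$ to a closed connected submanifold and apply Proposition \ref{prop:logsob}. Because $R\ge1$, a $C^2$-perturbation of size $C\delta$ changes $\int(4|\cd\sqrt u|^2+Ru)$ by a factor $1+O(\delta)$ and changes $\int u\log u$ by $O(\delta)$, provided the measure $u\,d\mu$ is kept fixed. The factor can be absorbed into $\tau$, and (3) follows.
\end{proof}

\begin{definition}
Let $r_0,\dots,r_k$ be positive, with $r_{j-1}<r_j/C_0$. A \emph{surgically modified flow} with these radii starts from $g_0$ and evolves by Ricci flow, except that at each positive multiple of $r_j^2/n$ we perform surgery on a maximal disjoint family of $j$-necks with radii in $[r_j,2r_j]$.
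\end{definition}

Such families are finite. Necks of different types are disjoint, because $C_0^{-1}\le r_j^2R\le C_0$ on those of type $j$. By \eqref{eq:evolve} and Lemma \ref{lem:surgery}, $f\le f_*$ at all times. Below, $C$ and $c$ denote positive constants which may depend on $g_0$, but not on $L$, $\delta$ or the radii.

\subsection{The derivative estimates}

\begin{proposition}\label{prop:grad}
Every surgically modified flow satisfies $|\cd\Rm|\le CR^{3/2}$ and $|\cd^2\Rm|+|\cd_t\Rm|\le CR^2$.
\end{proposition}
\begin{proof}
Let $\rho$ be the distance function of the metric $Rg$, and put $\alpha=\gamma/4$. We first show that, for a large constant $\Omega_0$,
\begin{equation}\label{eq:holder}
\Phi\doteqdot R(y)-R(x)-\Omega_0\rho(x,y)^\alpha\big(G(x)+G(y)\big)\le0.
\end{equation}
This holds initially, and it always holds when $\rho\ge1$. It also survives surgery. Indeed, a path of length less than $1$ in the new metric $Rg$ either avoids the modified set, in which case the old estimate applies, or lies in a capped neck, where $|\cd\log R|\le CR^{1/2}$.

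Suppose that $\Phi$ attains a positive maximum during a smooth interval, after its initial time. Let $\Gamma$ be a minimizing path from $x$ to $y$ for $\rho$, parametrized by $g$-arclength, with tangent $T$. With $w=\sqrt R$, its curvature vector is $\kappa=\cd^\perp\log w$. Choose orthonormal normal fields $E_1,\dots,E_{n-1}$ with $E_i'=-\kappa_iT$. For the variations $\exp_\Gamma(\e E_i)$, the first derivatives of $\int w\,ds$ vanish, and the second derivatives sum to
\[
\int\big(\Delta w-w''-|\cd^\perp w|^2/w-w\Ric(T,T)\big)\,ds.
\]
As an $n$th variation, prolong both ends of $\Gamma$ along $g$-geodesics. The first derivative is $J=w(x)+w(y)$, and the second is $\int w''$. Since $\partial_tw\ge\Delta w$, the sum of all $n$ second derivatives is at most $\partial_t\int w\,ds$. The endpoints move along geodesics in the directions of orthonormal frames. So, with $\Sigma=G(x)+G(y)$, Lemma \ref{lem:G} gives
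\begin{align*}
0&\le CR(y)^2+\Omega_0\rho^\alpha\Big[-\alpha(1-\alpha)\frac{J^2\Sigma}{\rho^2}+\sum_{x,y}\Big(\frac{2\alpha J}\rho|\cd G|-\gamma\frac{|\cd G|^2}G\Big)\Big]\\
&\le CR(y)^2-\tfrac\alpha2\Omega_0\rho^{\alpha-2}J^2\Sigma.
\end{align*}
As $\rho\le1$, this is impossible for large $\Omega_0$. This proves \eqref{eq:holder}.

Now let $\Omega$ be the maximum of $1$ and of $|\cd R|/R^{3/2}$ up to a given time. The functions $F_i=R^{-i-2}|\cd^i\Rm|^2$ satisfy $F_0\le C$ and
\begin{gather*}
\heat F_i\le R(-F_{i+1}+C\Omega^2F_i)\quad(i=0,1),\\
\heat F_2\le CR(\Omega^2F_2+F_1^2).
\end{gather*}
Apply the maximum principle to $F_1+C'\Omega^2F_0$ and then to $F_2+C'\Omega^2F_1$, with $C'$ large, using Lemma \ref{lem:surgery}(1) at surgery times. This gives $F_1\le C\Omega^2$ and $F_2\le C\Omega^4$. Taylor's formula for $R$ along a geodesic of length $\e\Omega^{-1}R^{-1/2}$, combined with \eqref{eq:holder}, yields
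\[
|\cd R|/R^{3/2}\le C(\e/\Omega)^{\alpha-1}+C\e\Omega.
\]
Taking $\e$ small shows that $\Omega\le C$.
\end{proof}

\subsection{The entropy estimate}

\begin{proposition}\label{prop:entropy}
If $L$ is large enough, depending only on $g_0$, then the following holds at any time $t_0$ of any surgically modified flow. If $\int u=1$ and $\tau_0R\le n$ on the support of $u$, then $\W(u,\tau_0)\ge-0.84$.
\end{proposition}
\begin{proof}
Put $\tau=\tau_0+t_0-t$ and $\mathcal V(u)=\W(u,\tau)+0.835\int u$. Extend $u$ backwards by the conjugate heat equation. Between surgeries, $\mathcal V$ is nondecreasing in $t$ by Perelman's formula \cite{Pe}.

At a surgery time, consider a capped $j$-neck on which $u$ has mass $\mu$. One of the $L$ annuli $L+i\le|y|\le L+i+1$ carries mass at most $\mu/L$. Choose $\theta$ equal to $\pi/2$ inside this annulus and to $0$ outside it, with $|\cd\theta|\le C/r_j$. Then
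\[
\mathcal V(u)\ge\mathcal V(u\cos^2\theta)+\mathcal V(u\sin^2\theta)-CL^{-1}(1+\tau r_j^{-2})\mu.
\]
The middle term is nonnegative, by Lemma \ref{lem:surgery}(3) and because the mass of $u\sin^2\theta$ is at most $1$. After doing this for every capped neck, we have a function which vanishes on the modified set, and we continue backwards with it. At $t=0$ we have $\mathcal V\ge0$ by Proposition \ref{prop:logsob}. It therefore suffices to prove, for each $j$, that
\begin{equation}\label{eq:sum}
\sum_i(1+\tau_ir^{-2})\mu_i\le C.
\end{equation}
Here $r=r_j$, the $\tau_i$ are the values of $\tau$ at the surgery times of type $j$, and $\mu_i\le1$ is the total mass of the corresponding capped necks.

Put $\beta=1+\gamma$. By Lemma \ref{lem:G}, $\heat G^\beta\ge cR^{\beta+1}$. Let $Y=\int G^\beta u$ and $I=\int R^{\beta+1}u$. Then $dY/d\tau\le-cI\le-cY^{1+1/\beta}$, and the cutoffs only decrease $Y$. Since $Y(\tau_0)\le C\tau_0^{-\beta}$, we get
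\[
Y(\tau)+\int_\tau^\infty I\le C\tau^{-\beta},\qquad\text{and hence}\qquad\int_{r^2}^\infty\tau I\,d\tau\le Cr^{2-2\beta},
\]
where $I=0$ outside the range of $\tau$.

The $\tau_i$ are spaced $r^2/n$ apart, so the terms of \eqref{eq:sum} with $\tau_i\le2r^2$ have bounded sum. The next term is bounded because $\mu_i\le Cr^{2\beta}Y(\tau_i)$. For the others, let $z=\int\phi(r^2R)u$, where $\phi\ge0$ is smooth, vanishes near $0$, and equals $1$ on $[C_0^{-1},\infty)$. Then $z\le Cr^{2\beta+2}I$, and Proposition \ref{prop:grad} gives $dz/d\tau\le Cr^{2\beta}I$. The cutoffs only decrease $z$, so
\[
\mu_i\le Cr^{2\beta}\int_{\tau_i-r^2/n}^{\tau_i}I\,d\tau.
\]
Multiplying by $\tau_ir^{-2}$ and summing proves \eqref{eq:sum}.
\end{proof}

We now fix $L$ and $\delta$. By Perelman's argument \cite[\S4]{Pe}, Propositions \ref{prop:grad} and \ref{prop:entropy} show that balls of radius $cR^{-1/2}$ are uniformly noncollapsed.

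\subsection{Neck detection}

\begin{lemma}\label{lem:detect}
There is $\e>0$, independent of the radii, with the following property. Suppose that the spacetime region $\{\e\le r_j^2R\le\e^{-1}\}$ of a surgically modified flow meets neither the initial time nor any capped neck of type other than $j$, and that $f\le c_j+\e$ on it. Then $f\le c_j-\e$ wherever $r_j^2R=2C_0$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples with $\e_i\to0$ and fixed $j$. Rescale them so that $r_j=1$, and centre them at the offending points, at time $0$. We pass to subsequences freely.

Consider points at which $f\to c_j$ and $R$ converges to a positive number. By Proposition \ref{prop:grad}, $R$ varies by a factor of at most $\frac43$ on backward parabolic neighbourhoods of a definite size, as far back as they exist. Suppose that these neighbourhoods meet no capped $j$-neck. Then they are free of surgeries, and Shi's estimates and noncollapsing give a smooth limit. On the limit, $f\le c_j$, with equality at the centre. By \eqref{eq:evolve} and the strong maximum principle, $f\equiv c_j$ and $D\equiv0$. So $\Rm$ is a $j$-cylinder at every point. The kernel of $\Ric$ is then parallel, again by the strong maximum principle. By Schur's lemma, the limit is locally a shrinking round $S^m\times\R^j$, where $m=n-j$.

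This argument applies at the base points, since $R\le C_0$ on capped $j$-necks. The limit has $R=2C_0$ and $f=c_j$ at time $0$, so we can repeat the argument at neighbouring points. We obtain a complete limit on a short time interval.

Suppose that the limit has been constructed on $[-T,0]$. Choose $\theta<1/n$, depending only on the scalar curvature at time $-T$, so small that $R$ varies by a factor of at most $\frac43$ and $f$ varies by less than $\e_0/2$ over times of length $\theta$. The interval $[-T-\theta,-T]$ contains at most one surgery time of type $j$. Just after that time, $f>c_j-\e_0$ on any ball of fixed radius about the base point, for large $i$. The components of capped necks have bounded diameter and contain points with $f\le c_j-\e_0$. So none of them meets such a ball, and the limit extends to $[-T-\theta/2,0]$. It follows that the limit is an ancient shrinking quotient $(S^m\times\R^j)/\Gamma$.

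We claim that $\Gamma$ is trivial. At a time when the sphere has radius $r$, put $\tau=r^2/(2m-2)$, so that $\tau R=m/2$. The Gaussian probability density $u\propto e^{-|y|^2/4\tau}$ on $S^m\times\R^j$ satisfies, by Stirling's formula,
\[
\W(u,\tau)=\log\Big(|S^m|\big(\tfrac{m-1}{2\pi e}\big)^{m/2}\Big)\le\tfrac12\log\tfrac2e.
\]
Replace $u$ by a compactly supported function of $|y|/\sqrt\tau$, at arbitrarily small cost, and push it forward to $\bar u=\sum_{a\in\Gamma}u\circ a$ on the quotient. This does not increase the gradient term. If $a\in\Gamma$ is nontrivial, then $u\circ a/u\to1$ as $\tau\to\infty$, pointwise in the variable $y/\sqrt\tau$ where $u>0$. So $\int\bar u\log\bar u\ge\int u\log u+\log2-o(1)$. As $\frac12\log\frac2e-\log2<-0.846$, this contradicts Proposition \ref{prop:entropy} for large $i$.

Thus the limit is the cylinder itself. Its radius is less than $1$ at time $0$, and it takes time at least $3/(2n)$ to shrink from $2$ to $1$. So there is a surgery time of type $j$ at which, for large $i$, the base point is the centre of a $j$-neck with radius in $[1,2]$. This neck is disjoint from all the necks on which surgery was performed, which contradicts maximality.
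\end{proof}

\section{Termination of the flow}

\begin{theorem}\label{thm:flow}
For suitable radii, the surgically modified flow has bounded curvature and becomes empty after finitely many surgeries.
\end{theorem}
\begin{proof}
Take $\e<C_0^{-1}$ as in Lemma \ref{lem:detect}, so small that $c_j+\e<c_{j+1}-\e$ for $j<k$, and $c_k+\e<f_*$. Put $f_k=f_*$, and $f_j=c_{j+1}-\e$ for $j<k$. We choose the radii by downward induction. Suppose that $r_k,\dots,r_{j+1}$ and $Q_j$ have been chosen so that
\begin{equation}\label{eq:ind}
f\le f_j\quad\text{wherever }R\ge Q_j,
\end{equation}
for all sufficiently small choices of the remaining radii. This holds for $j=k$. Enlarge $Q_j$ so that it exceeds the scalar curvature of $g_0$ and of all necks and capped necks of type greater than $j$.

Choose $f_j'>f_j$ so that the interval $[c_j+\e,f_j']$ lies below $\frac1{n-2}$ and contains none of the $c_i$. By Proposition \ref{prop:ODE} and compactness, $D\ge cR^2$ whenever $f$ lies in this interval. Let $\phi$ decrease from $\phi(Q_j)=f_j'$ to the constant value $c_j+\e$, which it takes on some interval $[Q',\infty)$. If $Q'$ is large, we can make $|R\phi'|+|R^2\phi''|$ as small as we like. Choose $r_j$ so that $\e r_j^{-2}>Q'$.

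We claim that $f<\phi(R)$ wherever $R\ge Q_j$. Surgeries of type at most $j$ take place where $\phi$ is constant, so they preserve this inequality by Lemma \ref{lem:surgery}(2). At a first point of equality we have $R>Q_j$ by \eqref{eq:ind}. There, \eqref{eq:evolve} and Proposition \ref{prop:grad} give
\[
0\le-2D+C\big(|R\phi'|+|R^2\phi''|\big)R^2<0.
\]
This proves the claim.

If the remaining radii are small enough, Lemma \ref{lem:detect} now gives $f\le c_j-\e$ on $\{r_j^2R=2C_0\}$. For $j\ge1$, the maximum principle and Lemma \ref{lem:surgery}(2) extend this bound to $\{r_j^2R\ge2C_0\}$, which is \eqref{eq:ind} for $j-1$. For $j=0$ the bound is impossible, because $f\ge0=c_0$. Hence $R<2C_0r_0^{-2}$ throughout the flow.

The curvature is therefore bounded, and the flow continues for as long as it is nonempty. Surgery does not decrease $\min R$, and $\heat R\ge\frac2nR^2$. So the flow is empty by time $n/(2\min R_{g_0})$. Only finitely many surgeries occur before then.
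\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:handle}]
We reverse the surgeries. A discarded sphere bounds a $0$-handle. If the manifold obtained by surgery on a $j$-neck bounds $W$, then the manifold before the surgery bounds $W$ with a $j$-handle attached. In all cases $j\le k<n/2$.
\end{proof}

\section{The topological classification}\label{sec:top}

We now allow $n\ge5$. Solving a quadratic equation shows that $|\sff|^2<a_p$ is equivalent to
\begin{equation}\label{eq:quad}
|\mathring\sff|^2+\tfrac{n-2p}{\sqrt{np(n-p)}}|\mn||\mathring\sff|<nK+\tfrac1n|\mn|^2.
\end{equation}
In particular, $a_p$ is nondecreasing in $p$. The next lemma is a homotopical form of the argument of \cite{LS,V1} (cf.\ \cite{ER}).

\begin{lemma}\label{lem:LS}
If $M$ satisfies \eqref{eq:pinch}, then $\pi_1(M)$ is free and $\pi_i(M)=0$ for $2\le i\le n-2$.
\end{lemma}
\begin{proof}
Let $P$ be a tangent $p$-plane, where $2\le p\le n-2$, and put $q=n-p$. Let $\mathbf a$ and $\mathbf b$ be the averages of $\sff(e,e)$ over orthonormal bases of $P$ and $P^\perp$. Write $\sff=\mathbf a\,g|_P+\mathbf b\,g|_{P^\perp}+\mathbf E$. Then $|\mathring\sff|^2=|\mathbf E|^2+\frac{pq}n|\mathbf a-\mathbf b|^2$, and so
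\begin{align*}
n\ip{\mathbf a}{\mathbf b}&=\tfrac1n|\mn|^2+\tfrac{q-p}n\ip\mn{\mathbf a-\mathbf b}-\tfrac{pq}n|\mathbf a-\mathbf b|^2\\
&\ge\tfrac1n|\mn|^2-\tfrac{|q-p|}{\sqrt{npq}}|\mn||\mathring\sff|-|\mathring\sff|^2+|\mathbf E|^2.
\end{align*}
By \eqref{eq:quad}, $|\mathbf E|^2<n(K+\ip{\mathbf a}{\mathbf b})$. Since $pq\ge n$, it follows that
\[
\Theta(P)\doteqdot2\sum_{i\le p<j}|\sff_{ij}|^2-pq\big(K+\ip{\mathbf a}{\mathbf b}\big)<0.
\]

Let $\phi^\alpha_t$ be the gradient flows on $M$ of the coordinate functions of $\R^{n+\ell+1}$. The Lawson--Simons formula \cite{LS} states that the second derivatives at $t=0$ of their Jacobians on $P$ sum to $\Theta(P)$. So, for a fixed small $t$, the average of the Jacobians of the maps $\phi^\alpha_{\pm t}$ is at most a constant $\theta<1$ on all $p$-planes. Given a Lipschitz map from a finite $p$-complex to $M$, composition with one of these diffeomorphisms therefore multiplies its $p$-volume by at most $\theta$. By iterating, we can homotope the map to have arbitrarily small volume. The Federer--Fleming projection \cite{FF} then pushes it into the $(p-1)$-skeleton of a triangulation of $M$.

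Applying this for $p=n-2,\dots,2$ shows that the inclusion of the $(n-2)$-skeleton factors up to homotopy through a graph. Hence $\pi_i(M)=0$ for $2\le i\le n-2$, and $\pi_1(M)$ embeds in a free group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:LS}, $F=\pi_1(M)$ is free, so its Whitehead group vanishes.

Suppose that $n\ge7$. By Theorem \ref{thm:handle}, $M=\partial W$, where $W$ is connected and has handles of index at most $k<n/2$. The dual handles show that $\pi_i(M)\to\pi_i(W)$ is an isomorphism for $i\le k$. The universal cover of $W$ is therefore $k$-connected and has the homotopy type of a $k$-complex, so it is contractible. Embed a wedge of circles in $W$ by a homotopy equivalence, and let $U$ be a regular neighbourhood of it. By general position, excision and duality, $W\setminus\operatorname{int}U$ is an $h$-cobordism from $\partial U$ to $M$. The $s$-cobordism theorem gives $M\cong\partial U$. Since $U$ is a ball with $1$-handles attached, $M$ is as claimed.

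Suppose now that $n=5$ or $6$. For orientable $M$, the following argument is that of \cite{GS,CW}. If $F$ is trivial, then $M$ is a homotopy sphere, and hence is diffeomorphic to $S^n$. Otherwise, let $X$ be a connected sum of $S^{n-1}$-bundles over $S^1$ with the same fundamental group and orientation character as $M$. Both universal covers have reduced homology only in degree $n-1$. By Poincar\'e duality, $\pi_{n-1}(X)$ and $\pi_{n-1}(M)$ are both isomorphic to $H^1(F;\Z F)$, twisted by the orientation character. The manifold $X$ is obtained by attaching an $n$-cell to a wedge of circles and $(n-1)$-spheres. So these isomorphisms are induced by a map $X\to M$, which is a homotopy equivalence by Whitehead's theorem.

The $L$-theory assembly map of a free group is an isomorphism for every orientation character \cite{Ca,BaL}. The surgery exact sequence \cite{Ra} therefore identifies the topological structure set of $X$ with the twisted homology group $H_{n+1}(BF,X;\mathbb L\langle1\rangle)$. This group vanishes, because $(BF,X)$ is $(n-1)$-connected and $L_1(\Z)=0$. Hence $M$ is homeomorphic to $X$. In dimensions $5$ and $6$, smoothings of $X$ are classified up to isotopy by $H^3(X;\Z/2)$ \cite{KS}, which is zero. So $M$ is diffeomorphic to $X$.
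\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SX}]
By \cite{SX}, applied if necessary to the orientable double cover, $\pi_1(M)$ is finite. Since $a_1\le a_2$, Theorem \ref{thm:main} shows that $M$ is diffeomorphic to $S^n$.
\end{proof}

\end{document}
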